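\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{cor}[subsection]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[subsection]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\A}{\mathbb A}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\DD}{\mathbb D}
\newcommand{\one}{\mathbf 1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\sr}{\mathsf r}
\newcommand{\ot}{\otimes}
\newcommand{\bt}{\boxtimes}
\newcommand{\wt}{\widetilde}
\newcommand{\cHom}{\mathcal H\mathit{om}}
\DeclareMathOperator{\Four}{Four}
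\DeclareMathOperator{\Rad}{Rad}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\re}{Re}

\title{The Fourier transform of \'etale sheaves in characteristic zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}
A Fourier transform on all objects of a sheaf theory requires an exponential sheaf on $\A^1$.
\'Etale sheaves in characteristic $p$ contain one. Regular holonomic $\mathcal D$-modules do not,
but they embed in the theory of all holonomic modules, which does, and which assigns the same
category to a point. For \'etale sheaves over a field $k$ of characteristic $0$ one uses
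one of two substitutes. The first is to restrict to homogeneous sheaves, as Laumon does \cite{Lau03},
or to monodromic sheaves, as Wang does \cite{Wang}. Wang's functor $\Four_B$ is an equivalence on
monodromic sheaves, but its inversion formula has a correction term. It differs from the Fourier--Deligne transform
by a ``universal Gauss sum'' that is defined only in characteristic $p$ \cite[\S4.6]{Wang}.
The second is to adjoin an exponential formally \cite{Katz,KS,FJ,GPL,CHS,Virk}; see \cite{Sch} for a
topological counterpart. This gives a Fourier transform with all the expected properties, but
stalks and cohomology groups are no longer Galois representations.

We determine when one can have both. For a prime $p\ne\ell$ and $r\ge1$, let $\Delta_{p^r}$ be the
central division algebra over $\Q$ with invariant $1/p^r$ at $\ell$, invariant $-1/p^r$ at $p$, and invariant $0$ elsewhere.
Our main result, Theorem \ref{main}, says that
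\emph{$\ell$-adic sheaves over $k$ embed fully faithfully in a six-functor formalism that has an
exponential sheaf, and whose stalks and cohomology groups are still Galois representations,
if and only if $k$ splits every $\Delta_{p^r}$.} In that case we obtain a Fourier equivalence on all
objects. The same condition is necessary and sufficient for the existence of a monodromic Fourier
transform that turns convolution into tensor product. It holds for $\Q^{\mathrm{ab}}$ and $\mathbb R$. It
fails for every finitely generated field and every finite extension of $\Q_p$.

In \S\ref{s:group} we show that convolution of monodromic sheaves on $\A^1_k$ is the tensor product of
representations of an extension $\wt G_k$ of the Galois group by $\widehat\Z(1)$.
In \S\ref{s:class} we compute the class of this extension and find the algebras $\Delta_{p^r}$.
In \S\ref{s:real} we attach representations of $\wt G_k$ to all exponential sheaves over $k$, for any $k$.
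The main result is proved in \S\ref{s:main}. The $\ell$-part of the obstruction vanishes, and in
\S\ref{s:FD} this gives a single Fourier transform over $\Z[1/\ell]$ for sheaves with pro-$\ell$ (for instance unipotent)
monodromy. It satisfies the exact inversion and K\"unneth formulas, and it specializes to a Fourier--Deligne transform over
every $\F_p$ and to the Fourier--Sato transform over $\C$.

\subsection{Earlier work}
The elements $J_\sigma$ and $\Gamma$ of \S\ref{s:group} are, up to normalization, the beta function of
Ihara and Anderson and Anderson's hyperadelic gamma function \cite{Ih,An89}. The factorization in Lemma \ref{gamma}
and its ambiguity by $\widehat\Z(1)$ are due to Anderson, who also constructed a related extension of the Taniyama group \cite{An86}.
We have not found its Brauer class in the literature.
Illusie \cite{Ill17} compares tame convolution with tensor product by means of a universal Jacobi sum.
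Deligne observed that a Thom--Sebastiani formula with the ordinary tensor product would require a
Galois character of weight one (see \cite[\S1.4]{DS}); our class $\beta_2$ is the obstruction to the existence of that character.
The categories $E(X)$ and $\cP(k)$ below are those of \cite{Katz,KS,FJ}. Passing to modules over the algebra that
represents a realization is a device from the theory of motives \cite{CD,Drew}.
Over $p$-adic fields containing $\mu_{p^\infty}$ there is an analytic Fourier transform due to Ramero \cite{Ram};
these fields satisfy our criterion.

\subsection{Notation and terminology}
Fix a prime $\ell$. Let $\cO$ be the ring of integers of a finite extension of $W(\overline\F_\ell)[1/\ell]$, and let
$\Lambda$ be either its fraction field or its residue field $\overline\F_\ell$.
We write $\Rep(G)$ for the finite-dimensional continuous $\Lambda$-representations of a profinite group $G$.
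A tensor functor is a linear symmetric monoidal functor.

The field $k$ has characteristic $0$ and absolute Galois group $G_k$. We fix embeddings of $\overline\Q$ in $\bar k$ and in $\C$.
The base $S$ is $\Spec k$ or $\Spec\Z[1/m]$ with $\ell\mid m$, and $\pi=\pi_1(S)$. Put
$\mu_n=\mu_n(\overline\Q)$ and $T=\varprojlim\mu_n$, the limit being over all $n$ invertible on $S$.
Schemes are separated and of finite type over $S$. We put $D(X)=D^b_c(X,\Lambda)$, with its six operations and
their $\infty$-categorical enhancement \cite{LZ}. Functors are derived.
We write $j:\Gm\to\A^1$ for the inclusion, $h$ for the projection of $\A^1$ to its base, and $\add$ for addition.

A complex on a vector bundle is \emph{monodromic} if its pullback along each geometric orbit map
$\lambda\mapsto\lambda v$ has lisse cohomology sheaves whose monodromy factors through $T$.
For $S=\Spec k$ this is Verdier's notion \cite{Ver}. For $S=\Spec\Z[1/\ell]$ it means that the monodromy is pro-$\ell$.
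These complexes form a category $D_{\mathrm{mon}}(V)$.

\section{Convolution and the group $\wt\pi$}\label{s:group}

\subsection{Exponential sheaves}
Convolution on $D(\A^1_X)$ is $K*K'=\add_!(K\bt_XK')$. Its unit $\delta=0_*\Lambda$ lies in an exact triangle
\[ \one\to\delta\to\Lambda(1)[2],\qquad \one=j_*\Lambda(1)[1], \]
and $K*\Lambda(1)[2]=h^!h_!K$. So $\Pi(K)=K*\one$ is a projector onto
\[ E(X)=\{K\in D(\A^1_X): h_!K=0\}, \]
and it identifies $E(X)$ with the quotient $D(\A^1_X)/h^*D(X)$. The category $E(X)$ is symmetric monoidal with unit $\one$, and
$\iota_0=\Pi\circ0_*:D(X)\to E(X)$ is a tensor functor.

\subsection{Monodromic objects}\label{tame}
We use the following consequences of Abhyankar's lemma; see \cite[XIII]{SGA1} and \cite[Th.\ finitude, Appendice]{SGA4h}.
First, $\pi_1(\mathbb G_{m,S},1)=T\rtimes\pi$. Second, a lisse sheaf on the complement of disjoint sections of $\mathbb P^1$ over a smooth
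$S$-scheme is tame. Hence its direct images to $\mathbb P^1$ and to the base commute with base change and with tensoring by
complexes on the base, and they are lisse along the sections and on the base.

If $L$ is lisse on $\mathbb G_{m,S}$, then $h_!j_*L=0$. Indeed, this can be checked over $\C$, where $j_*L$ is the
proper direct image of a local system on $[0,\infty)\times S^1$. So if $K\in D(\A^1_S)$ has lisse cohomology on $\Gm$,
then $h_!K=0^!K$, and $K$ lies in $E(S)$ if and only if $K=j_*j^*K$.

Let $\cM(S)\subset E(S)$ consist of the objects $j_*L[1]$ with $L$ lisse. The functor
\[ \omega(K)=1^*K(-1)[-1] \]
is an equivalence $\cM(S)\to\Rep(T\rtimes\pi)$. It does not take convolution to tensor product, and
the aim of this section is to correct the group so that it does.

\begin{thm}\label{tann}
The category $\cM(S)$ is closed under convolution. There is a canonical extension of profinite groups
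\[ 1\to T\to\wt\pi\to\pi\to1 \]
such that the underlying vector space of $\omega$ lifts to a tensor equivalence
$(\cM(S),*)\to(\Rep(\wt\pi),\ot)$. Under this equivalence $\iota_0$ is inflation from $\pi$.
\end{thm}

We write $\wt G_k$ for $\wt\pi$ when $S=\Spec k$. The proof uses two lemmas.
For $R=\cO/\ell^r$, $\cO$ or $\Lambda$, let $\overline\cM_R$ be the category of objects $j_*L[1]$ on $\A^1_{\overline\Q}$, where
$L$ is a lisse sheaf of free $R$-modules whose monodromy factors through $T$. It is unchanged if
$\overline\Q$ is replaced by $\bar k$ or $\C$. The first lemma is the multiplicativity of the Fourier--Sato transform \cite[\S3.7]{KaS}.

\begin{lem}\label{halfplane}
The category $\overline\cM_R$ is closed under convolution. There are isomorphisms
$c:\omega(K)\ot\omega(K')\to\omega(K*K')$, compatible with change of $R$, which make $\omega$ a tensor functor to
representations of $T$.
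\end{lem}
\begin{proof}
We work over $\C$. Put $H=\{\re x\le0\}$ and $\sr(K)=R\Gamma_c(H,K)$. If $K$ is lisse on $\C^\times$ and
$h_!K=0$, then $\sr(K)=R\Gamma_c(\C-H,K)[1]=\omega(K)$. By \S\ref{tame} this applies to $K*K'$ as well.
Restriction to a closed subset gives a map
\[ \sr(K*K')=R\Gamma_c(\{\re(x+y)\le0\},K\bt K')\to R\Gamma_c(H\times H,K\bt K')=\sr(K)\ot\sr(K'), \]
which is associative, commutative and unital. The complement of $H\times H$ is the disjoint union of
$\{\re x>0,\ \re y\le-\re x\}$ and its mirror image. The first piece is fibered in closed half-planes on which the
complex is constant, so its compactly supported cohomology vanishes. The same holds for the second. Hence the map is an isomorphism, and we let $c$
be its inverse. The construction works in the family of half-planes $e^{i\vartheta}H$, so $c$ commutes with monodromy.
\end{proof}

Let $A=\cO[[T]]$, with coproduct $\Delta$. An element $\sigma$ of the Galois group of the generic point of $S$ acts on
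$\overline\cM_R$ by a tensor autoequivalence. Transport of structure gives isomorphisms
$\sigma:\omega(K)\to\omega(\sigma K)$, semilinear over $A$. Define $J_\sigma$ by
\begin{equation}\label{eq:J} \sigma\circ c=c\circ J_\sigma\circ(\sigma\ot\sigma). \end{equation}
For each $r$ this is a natural automorphism of the functor $(N,N')\mapsto N\ot N'$ on representations of $T$ that are free over $\cO/\ell^r$.
Evaluating on regular representations shows that it is multiplication by a unit $J_\sigma\in\cO[[T\times T]]$.
Let $K_n$ be the object over $S$ with $\omega(K_n)=(\cO/\ell^r)[\mu_n]$. The image of $J_\sigma$ in
$(\cO/\ell^r)[\mu_n\times\mu_n]$ is $c^{-1}\sigma c(1\ot1)$, computed in $\omega(K_n*K_n)$.
Since $K_n*K_n$ is lisse on $\mathbb G_{m,S}$, the map $\sigma\mapsto J_\sigma$ factors continuously through $\pi$.
By \eqref{eq:J} we have $J_{\sigma\tau}=J_\sigma\,\sigma(J_\tau)$. Both $c$ and $c\circ J_\sigma$ are tensor structures on $\omega$, so
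$J=J_\sigma$ is symmetric, becomes $1$ under either augmentation, and satisfies
\[ (J\ot1)\,(\Delta\ot\id)(J)=(1\ot J)\,(\id\ot\Delta)(J). \]

\begin{lem}[Anderson]\label{gamma}
The units $\Gamma\in A$ with $J_\sigma\,\Delta(\Gamma)=\Gamma\ot\Gamma$ form a torsor under $T$.
\end{lem}
\begin{proof}
Let $R$ be an Artinian quotient of $\cO$, and give $R[\mu_n]$ the coproduct $x\mapsto J_\sigma\Delta(x)$.
By the identities above, its dual $Y$ is a commutative unital $R$-algebra on which $\mu_n$ acts.
The map $Y\ot Y\to\prod_{\mu_n}Y$ is dual to $x\ot\zeta\mapsto J_\sigma\Delta(x)(1\ot\zeta)$, which is bijective because $J_\sigma$ is a unit.
So $\Spec Y$ is a torsor under the constant group $\mu_n$. It is trivial because $R$ is strictly henselian.
Its $R$-points are the solutions $\Gamma\in R[\mu_n]$ of augmentation $1$. The translates $\zeta\Gamma$ of a point form a basis
of $R[\mu_n]$, so $\Gamma$ is a unit; conversely a unit solution has augmentation $1$. Now take the limit of these finite torsors over $n$ and $R$.
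\end{proof}

\begin{proof}[Proof of Theorem \ref{tann}]
The first assertion follows from \S\ref{tame} and Lemma \ref{halfplane}. Define
\[ \wt\pi=\{(\sigma,\Gamma)\in\pi\times A^\times: J_\sigma\Delta(\Gamma)=\Gamma\ot\Gamma\},\qquad
(\sigma,\Gamma)(\sigma',\Gamma')=(\sigma\sigma',\Gamma\,\sigma(\Gamma')). \]
By Lemma \ref{gamma} this is an extension of $\pi$ by $T$. It is profinite, since $\Gamma$ takes finitely many values in each
$(\cO/\ell^r)[\mu_n]$. Let $(\sigma,\Gamma)$ act on $\omega(K)$ by $\Gamma\circ\sigma$. Then
\[ \Gamma\sigma\circ c=c\circ\Delta(\Gamma)J_\sigma\circ(\sigma\ot\sigma)=c\circ(\Gamma\sigma\ot\Gamma\sigma), \]
so we get a tensor functor to $\Rep(\wt\pi)$. Conversely, a representation of $\wt\pi$ is an $A$-module, and the operator
$\Gamma^{-1}\circ(\sigma,\Gamma)$ depends only on $\sigma$. These operators define a continuous action of $T\rtimes\pi$.
The two constructions are mutually inverse.
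\end{proof}

\begin{rem}
Wang's kernel $B$ is the pullback of $\one(-1)[-1]$ by $x\mapsto1-x$, so $h_!(K\ot B)=\omega(\Pi K)$.
The stalk of $\Four_B(M)$ at a linear form $\xi$ is therefore a shift of $\omega(\Pi\,\xi_!M)$, with the uncorrected Galois action.
Thus $J_\sigma$ measures the failure of the K\"unneth formula for $\Four_B$.
\end{rem}

\section{The class of the extension}\label{s:class}

Put $\wt\pi_n=\wt\pi/T^n$, an extension of $\pi$ by $\mu_n$. By the proof of Lemma \ref{gamma}, it is the group of pairs
$(\sigma,\Gamma)$ with $\Gamma\in\overline\F_\ell[\mu_n]^\times$ and $J_\sigma\Delta(\Gamma)=\Gamma\ot\Gamma$. In particular it is pulled back
from $\Spec\Z[1/n\ell]$. Let $\beta_n\in H^2(G_\Q,\mu_n)\subset\Br(\Q)$ be its class over $\Q$.
The following holds after fixing one overall sign, which depends only on conventions and does not affect splitting fields.

\begin{thm}\label{class}
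We have $\beta_{\ell^r}=0$, and $\beta_{p^r}$ is the class of $\Delta_{p^r}$ for $p\ne\ell$.
\end{thm}

The main point is the invariant at $\ell$. Let $n\ge3$ be prime to $\ell$ and let $F=\Q(\mu_n)$.
Embed $\overline\Q$ in $\overline\Q_\ell$, and identify the residue field of the latter with that of $\cO$.
This fixes a place $\lambda$ of $F$ and an embedding $\Z[\mu_n]\subset\cO$. For $a\in\Z/n$ let $\chi_a:\mu_n\to\cO^\times$ be
$\zeta\mapsto\zeta^{-a}$. We view $\Gamma$ and $J_\sigma$ as functions of these characters, so that the defining equation reads
\[ J_\sigma(a,b)=\Gamma(a)\Gamma(b)/\Gamma(a+b). \]
Write $[a]\in\{0,\dots,n-1\}$ for the least residue, and put $\epsilon(u)=([ua]+[ub]-[u(a+b)])/n$ for $u\in(\Z/n)^\times$.

For a prime $\mathfrak p\nmid n$ of $F$ with residue field $\F_q$, identify $\mu_n$ with its reduction and put
\[ g(a)=-\sum_{x\in\F_q^\times}\chi_a(x^{(q-1)/n})\psi(x),\qquad J_{a,b}(\mathfrak p)=\frac{g(a)g(b)}{g(a+b)}\in F, \]
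where $\psi$ is any nontrivial additive character. The theorem of Stickelberger and Weil \cite{Weil} states that if
$\alpha\in F^\times$ is sufficiently close to $1$ at the primes dividing $n$, then
\begin{equation}\label{eq:weil}
\prod_{\mathfrak p}J_{a,b}(\mathfrak p)^{v_{\mathfrak p}(\alpha)}=\prod_{u\in(\Z/n)^\times}\sigma_u^{-1}(\alpha)^{\epsilon(u)},
\end{equation}
where $\sigma_u(\zeta)=\zeta^u$.

Let $I\subset G_{\Q_\ell}$ be the inertia group. For $m$ prime to $\ell$, let $t_m:I\to\mu_m$ be the tame character
$\tau\mapsto\tau(\ell^{1/m})/\ell^{1/m}$, and let $\theta_m:I\to\overline\F_\ell^\times$ be its reduction. Let $f$ be the order of $\ell$ modulo $n$,
and put $Q=\ell^f$.

\begin{lem}\label{inertia}
For $\tau\in I$, the reduction of $J_\tau(a,b)$ is $\theta_{Q-1}(\tau)^{\sum_{i=0}^{f-1}\ell^i\epsilon(\ell^{-i})}$.
\end{lem}
\begin{proof}
Both sides are $1$ if $a$ or $b$ is zero, so assume neither is. Let $L_a$ be the Kummer sheaf with monodromy $\chi_a$, trivialized at $1$.
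Apply \eqref{eq:J} to $j_*L_a(1)[1]$ and $j_*L_b(1)[1]$. It shows that the restriction of $J(a,b)$ to $G_F$ is the character
\[ H^1_c\bigl(\A^1_{\overline\Q}-\{0,1\},\,L_a(x)\ot L_b(1-x)\bigr)(1), \]
which is unramified outside $n\ell$. By the trace formula, geometric Frobenius at $\mathfrak p$ acts on the untwisted group by
\[ -\sum_{x\ne0,1}\chi_{-a}(x^{(q-1)/n})\,\chi_{-b}((1-x)^{(q-1)/n})=q/J_{a,b}(\mathfrak p). \]
So the character sends arithmetic Frobenius at $\mathfrak p$ to $J_{a,b}(\mathfrak p)$.

Let $\bar J$ be its reduction. Normalize the reciprocity maps $\mathrm{rec}_v$ so that uniformizers go to arithmetic Frobenius elements.
Take $\alpha\in F^\times$ that is a unit at $\lambda$, with residue $\bar\alpha$, and close to $1$ at all other primes dividing $n\ell$.
Then $\sigma_u^{-1}(\alpha)$ reduces at $\lambda$ to $\bar\alpha^{\ell^i}$ if $u=\ell^{-i}$, and to $1$ if $u$ is not a power of $\ell$.
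Global reciprocity and \eqref{eq:weil} give
\[ \bar J(\mathrm{rec}_\lambda\alpha)=\bar\alpha^{-\sum_i\ell^i\epsilon(\ell^{-i})}. \]
Such $\alpha$ are dense in the local units, and $\theta_{Q-1}(\mathrm{rec}_\lambda\alpha)=\bar\alpha^{-1}$ by \cite[\S1.5]{Serre}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{class}]
Keep $n$ as above. Put $z=\theta_{n(Q-1)}$, so that $z^n=\theta_{Q-1}$ and $z^{Q-1}=\theta_n$, and define
\[ w(a)=\sum_{i=0}^{f-1}\ell^i[\ell^{-i}a],\qquad \Gamma_\tau(a)=z(\tau)^{w(a)}. \]
We have $w(a)+w(b)-w(a+b)=n\sum_i\ell^i\epsilon(\ell^{-i})$, and $I$ acts trivially on $\mu_n$. So by Lemma \ref{inertia},
$s(\tau)=(\tau,\Gamma_\tau)$ is a continuous homomorphic section of $\wt\pi_n$ over $I$.

Let $\varphi\in G_{\Q_\ell}$ be an arithmetic Frobenius, let $\wt\varphi\in\wt\pi_n$ be a lift, and put $\tau'=\varphi\tau\varphi^{-1}$.
The group law gives $\wt\varphi\,s(\tau)\,\wt\varphi^{-1}=(\tau',\varphi(\Gamma_\tau))$. Here
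$\varphi(\Gamma_\tau)(a)=\Gamma_\tau(\ell a)$, while $\Gamma_{\tau'}(a)=\Gamma_\tau(a)^\ell$. The sum defining $w$ telescopes:
\[ w(\ell a)-\ell\,w(a)=-(Q-1)[\ell a]. \]
Therefore $\varphi(\Gamma_\tau)(a)/\Gamma_{\tau'}(a)=\theta_n(\tau)^{-\ell a}=\theta_n(\tau')^{-a}$, which is the reduction of $\chi_a(t_n(\tau'))$. That is,
\[ \wt\varphi\,s(\tau)\,\wt\varphi^{-1}=t_n(\tau')\,s(\tau'). \]
So the Hochschild--Serre isomorphism
\[ H^2(G_{\Q_\ell},\mu_n)\cong H^1(G_{\Q_\ell}/I,\Hom(I,\mu_n))\cong\Z/n \]
sends $\beta_n$ to the class $\varphi\mapsto t_n$, which corresponds to $1$. Up to a universal sign, this isomorphism is $n$ times the local invariant.
Thus $\beta_n$ has invariant $1/n$ at $\ell$.

For every prime $p$ we have $\beta_{p^r}=p\,\beta_{p^{r+1}}$ in $\Br(\Q)$. This extends the computation to $n=2$, and it shows
that the real invariants vanish. Since the extension comes from $\Z[1/p\ell]$, the invariants of $\beta_{p^r}$ vanish at all
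primes other than $p$ and $\ell$. The invariants of a Brauer class determine it and have sum zero. Both assertions follow.
\end{proof}

\begin{cor}\label{split}
(i) The map $\wt G_k\to G_k$ has a continuous homomorphic section if and only if $k$ splits every $\Delta_{p^r}$.

\noindent(ii) For $S=\Spec\Z[1/\ell]$, the map $\wt\pi\to\pi$ has such a section.
\end{cor}
\begin{proof}
(i) By the theorem, the condition says that every $\wt\pi_n$ splits. The conjugacy classes of sections of $\wt\pi_n$ then form a
torsor under $k^\times/k^{\times n}$. These groups have surjective transition maps, so every section of $\wt\pi_n$ lifts to $\wt\pi_{nn'}$.
Hence we can choose compatible sections for $n=1!,2!,\dots$.

(ii) The group $H^2(\pi,\mu_{\ell^r})$ injects into $H^2(S,\mu_{\ell^r})$. The latter injects into $\Br(\Q)$, because $S$ is regular with
trivial Picard group. So each $\wt\pi_{\ell^r}$ splits. It has finitely many sections, since $H^1(\pi,\mu_{\ell^r})$ is finite, and we pass to the limit.
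\end{proof}

\section{Realization of exponential sheaves}\label{s:real}

Let $S=\Spec k$, and let $\cP(k)\subset E(k)$ consist of the perverse sheaves. The compactly supported cohomology of a perverse sheaf on $\A^1$
lies in degrees $0$ and $1$. It follows that $\cP(k)$ is closed under kernels, cokernels and extensions, and that it contains the perverse cohomology
sheaves of every object of $E(k)$. A nonzero object of $\cP(k)$ is not punctual, so it has positive generic rank.

\begin{thm}\label{sp}
The category $\cP(k)$ is rigid under convolution. There is an exact faithful tensor functor
\[ \Sp:\cP(k)\to\cM(k)\cong\Rep(\wt G_k) \]
which preserves generic rank, with an isomorphism of tensor functors $\Sp\circ\,\iota_0\cong\iota_0$.
\end{thm}

Rigidity is known \cite{KS,FJ}, and the underlying vector space of $\Sp(K)$ is the nearby fiber at infinity used there.
What we need is the action of $\wt G_k$.

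\begin{proof}
Let $\Psi:D(Y\times\Gm)\to D(Y)$ denote nearby cycles at $u=0$, where $u$ is the coordinate on $\Gm$. We descend them to $k$ using the section
$G_k\to G_{k((u))}$ that fixes a compatible system of roots of $u$. For $K\in D(\A^1)$ put $\Sp(K)=\Psi(K(x/u))$.
Near a point with $x\ne0$ and $u=0$, the complex $K(x/u)$ is lisse away from $u=0$. So $\Sp(K)$ is lisse on $\Gm$, and it has the same generic
rank as $K$ in each degree.

Nearby cycles commute with external products \cite[Th\'eor\`eme 4.7]{Ill94}. Combining this with the base change map
$\add_!\Psi\to\Psi\add_!$ gives an associative and commutative map
\begin{equation}\label{eq:lax} \Sp(K)*\Sp(K')\to\Sp(K*K'). \end{equation}
Compactify addition to the projection $\mathbb P^1_x\times\A^1_y\to\A^1_y$. By proper base change, \eqref{eq:lax} is an isomorphism provided that the extension by
zero of $K(x/u)\ot K'((y-x)/u)$ has no nearby cycles along $x=\infty$. Near such a point, both $x/u$ and $(y-x)/u$ avoid the
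singularities of $K$ and $K'$. So the complex is lisse on the complement of the normal crossings divisor $\{u=0\}\cup\{x=\infty\}$.
We may check the vanishing for a lisse torsion sheaf on this complement. After a root of $u$ is extracted, such a sheaf extends across $u=0$ and is tame along
$x=\infty$. Its extension by zero is then locally acyclic, which proves the vanishing.

The same argument gives $h_!\Sp\cong h_!$. Also $\Sp$ fixes complexes supported at $0$ and complexes pulled back from $k$.
So $\Sp$ is a tensor endofunctor of $E(k)$ with $\Sp\circ\,\iota_0\cong\iota_0$. By \S\ref{tame} it takes $\cP(k)$ to $\cM(k)$. It is exact there, and it is
faithful because it preserves generic rank. For $K,K'\in\cP(k)$, the isomorphism \eqref{eq:lax} shows that $K*K'$ is generically
concentrated in degree $-1$. Its perverse cohomology in nonzero degrees has generic rank zero and therefore vanishes. Thus $K*K'\in\cP(k)$.

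An abelian tensor category with $\operatorname{End}(\one)=\Lambda$ and an exact faithful tensor functor to finite-dimensional vector spaces is rigid if its
objects of dimension one are invertible \cite[Proposition 1.20]{DM}. Let $K\in\cP(k)$ have generic rank one. Its Euler characteristic is zero, so the dimensions
of its vanishing cycles add up to one. Hence $K$ has exactly one singular point, which is rational, and $K$ is a translate of a rank one object of $\cM(k)$.
It is invertible by Theorem \ref{tann}.
\end{proof}

\begin{rem}
For a variety $X$ over $k$ with a function $f$, put $H^i_c(X,f)=\Sp({}^pH^i\,\Pi f_!\Lambda)$. These are representations of $\wt G_k$.
They satisfy the K\"unneth formula, and for $f=0$ they are the usual Galois representations. No hypothesis on $k$ is needed.
\end{rem}

\section{Exponential extensions and their Fourier transform}\label{s:main}

An \emph{exponential extension} over $k$ is a $\Lambda$-linear six-functor formalism $X\mapsto D'(X)$ on $k$-schemes, together with the following data.
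\begin{enumerate}
\item[(a)] Fully faithful functors $\iota:D(X)\to D'(X)$ that commute with the six operations, and that are equivalences when $X$ is the spectrum of a finite extension of $k$.
\item[(b)] An object $\cE\in D'(\A^1)$ with $\add^*\cE\cong\cE\bt\cE$, $\;0^*\cE\cong\iota\Lambda$ and $h_!\cE=0$.
\end{enumerate}
Let $V\to X$ be a vector bundle of rank $d$. Let $\pr$ and $\pr^\vee$ be the projections of $V^\vee\times_XV$ to $V$ and $V^\vee$, and let $\mu$ be the pairing. Put
\begin{equation*}\Four_V(M)=\pr^\vee_!(\pr^*M\ot\mu^*\cE)[d].\end{equation*}

\begin{thm}\label{main}
For a field $k$ of characteristic $0$, the following are equivalent.
\begin{enumerate}
\item[(i)] There is an exponential extension over $k$.
\item[(ii)] There is a triangulated tensor functor $\Phi:(D_{\mathrm{mon}}(\A^1_k),*)\to(D_{\mathrm{mon}}(\A^1_k),\ot)$ such that
$\Phi\circ0_*\cong h^*$ as tensor functors and $\Phi(\Lambda)$ is supported at $0$.
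\item[(iii)] There is a tensor functor $\rho:\cP(k)\to\Rep(G_k)$ with $\rho\circ\iota_0\cong\id$ as tensor functors.
\item[(iv)] The field $k$ splits $\Delta_{p^r}$ for all $p\ne\ell$ and all $r\ge1$.
\end{enumerate}
If these conditions hold, the extension can be chosen to satisfy Verdier biduality and so that each $\Four_V:D'(V)\to D'(V^\vee)$ is an equivalence. Moreover
$\Four_V$ commutes with base change, takes $\iota D_{\mathrm{mon}}(V)$ onto $\iota D_{\mathrm{mon}}(V^\vee)$, and satisfies
\begin{equation}\label{eq:form}
\begin{aligned}
\Four_{V^\vee}\Four_V&\cong[-1]^*(-d), &\qquad \Four_{V\times V'}(M\bt M')&\cong\Four_VM\bt\Four_{V'}M',\\
\DD\Four_V&\cong[-1]^*\Four_V\DD\,(d), & \Four_{V'}f_!&\cong(f^\vee)^*\Four_V[d'-d],
\end{aligned}
\end{equation}
where $V'$ has rank $d'$ and $f:V\to V'$ is linear.
\end{thm}

We first carry out the construction, in a form that also applies over $\Z[1/\ell]$. Then we prove that (iv) is necessary.

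\subsection{The algebra $\cA$}\label{alg}
Let $S$ be $\Spec k$ or $\Spec\Z[1/\ell]$, and suppose we are given a continuous section of $\wt\pi\to\pi$. Let $\cC=\cM(S)$; if $S=\Spec k$ we also allow $\cC=\cP(k)$.
In each case $\cC$ is rigid and closed under extensions in $E(S)$. Theorems \ref{tann} and \ref{sp}, followed by restriction along the section, give an exact tensor functor
$\rho:\cC\to\Rep(\pi)$ with $\rho\iota_0\cong\id$. Extend $\rho$ to ind-objects, let $\rho_*$ be its right adjoint, and put
\[ \cA=\rho_*\Lambda. \]
This is a commutative algebra in $\Ind\cC$. Mapping spaces in $\cC\subset E(S)$ are discrete, so $\cA$ is also a commutative algebra in the
$\infty$-category $\Ind E(S)$. For $K\in\cC$, rigidity gives the projection formula, and hence natural isomorphisms of $\cA$-modules
\begin{equation}\label{eq:triv} K*\cA\cong\rho_*\rho(K)\cong\iota_0\rho(K)*\cA. \end{equation}
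The right adjoint of $\iota_0:D(S)\to E(S)$ is $\Theta(K)=h_*\cHom(\one,K)$. We extend it to ind-objects.

\begin{lem}\label{acyclic}
For $N\in D(S)$, the unit map $N\to\Theta(\iota_0N*\cA)$ is an isomorphism.
\end{lem}
\begin{proof}
For $K\in\cC$ we claim three things. First, $\Theta(\iota_0N*K)=N\ot\Theta(K)$. Second, $\Theta(K)$ has lisse cohomology, in degrees $0$ and $1$ only. Third, there is a lisse sheaf
$U$ on $S$ and a map $\Theta(K)\to U$ that is injective on $H^0$.

If $K=j_*L[1]$, then $\Theta(K)=(hj)_*L(-1)$. The claims follow from \S\ref{tame}, with $U=1^*L(-1)$.
Now let $K\in\cP(k)$. The first claim holds because $N$ is dualizable. The second follows from the triangle
$h_*K(-1)[-2]\to0^!K\to\Theta(K)$, since $h_*K$ lies in degrees $-1,0$ and $0^!K$ in degrees $0,1$. For the third, choose $a\in k^\times$ at which $K$ is lisse, and restrict to $a$.
This gives $\Theta(K)\to U=a^*K(-1)[-1]$. If a morphism $\one\to K$ over $\bar k$ vanishes at $a$, its image has generic rank zero, so the morphism is zero. This proves the claims.

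It remains to show that $H^0\Theta(\cA)=\Lambda$ and $H^1\Theta(\cA)=0$ in $\Ind\Rep(\pi)$.
The functor $H^0\Theta\circ\rho_*$ is right adjoint to $\rho\iota_0\cong\id$, which gives the first equality.
For the second, let $K\in\cC$ and put
\[ K'=\operatorname{Cone}\bigl(\iota_0\Theta(K)\to K\oplus\iota_0U\bigr). \]
The cone of $K\to K'$ is $\iota_0$ of the cone of $\Theta(K)\to U$, which is a lisse sheaf in degree $0$. So $K'\in\cC$, and $K\to K'$ is injective.
By adjunction $\Theta(K)\to\Theta(K')$ factors through $U$, so it is zero on $H^1$. Hence the composite
\[ K\to\rho_*\rho(K)\to\rho_*\rho(K'), \]
which factors through $K'$, is zero on $H^1\Theta$. By \eqref{eq:triv} and the first claim, the second arrow induces
$\rho(K)\ot H^1\Theta(\cA)\to\rho(K')\ot H^1\Theta(\cA)$. This is injective because $\rho$ is exact. So the first arrow is zero on $H^1\Theta$.
Every map $K\to\cA$ factors through that arrow, and $\cA$ is a filtered colimit of objects of $\cC$. Therefore $H^1\Theta(\cA)=0$.
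\end{proof}

For $K\in D(\A^1_X)$, let $K_\cA=\Pi(K)*\cA$ be the free $\cA$-module in $\Ind E(X)$. Define $D'(X)$ to be the thick subcategory of $\cA$-modules generated by these objects.
Put $\iota(M)=(0_*M)_\cA$. Let $\cE\in D'(\A^1)$ be the free module on the constant sheaf of the diagonal in $\A^1\times\A^1$.

\begin{prop}\label{constr}
The categories $D'(X)$ form a six-functor formalism with Verdier biduality. The functor $\iota$ is fully faithful and commutes with the six operations.
The object $\cE$ satisfies \textup{(b)}. The functors $\Four_V$ are equivalences that commute with base change and satisfy \eqref{eq:form}.
\end{prop}
\begin{proof}
The categories $D(\A^1_X)$ form a six-functor formalism, with convolution as tensor product and the usual four functors of $f\times\id$. The internal Hom is
$\pr_{1*}\cHom(\pr_2^*K,\add^!K')$. The functor $0_*$ commutes with all six operations.
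The subcategories $h^*D(X)$ are stable under the four functors. They consist of the modules over the idempotent algebra $\Lambda(1)[2]$, so they
absorb convolution and internal Hom in either variable. Hence the six operations descend to $E(X)$, and $\Pi$ commutes with them (compare \cite{GPL,Virk}).

The functors $f^*$, $f_!$ and $K*(-)$ are linear over $E(S)$. So they extend to ind-objects and then to $\cA$-modules, together with the base change and projection formulas.
Let $g$ be the right adjoint of one of them on ind-objects. It commutes with filtered colimits, and with convolution by dualizable objects of $E(S)$.
Since $\cA$ is a filtered colimit of such objects, $g(K')*\cA\to g(K'*\cA)$ is an isomorphism. The right adjoint on modules is computed on underlying objects.
Therefore $K\mapsto K_\cA$ commutes with all six operations, and they preserve $D'$.

Let $\omega_X$ be the dualizing complex. In $D(\A^1_X)$, the internal Hom from $K$ to $0_*\omega_X$ is $[-1]^*\DD K$. This functor is an anti-equivalence, so the biduality map of $K$ is an isomorphism.
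The same then holds for $K_\cA$, and so for every object of $D'(X)$.

Let $M,M'\in D(X)$, and let $N\in D(S)$ be the direct image of $\cHom(M,M')$. By what we have proved and Lemma \ref{acyclic},
\[ \Hom(\iota M,\iota M')=\Hom(\iota\Lambda,\iota N)=\Hom(\Lambda,\Theta(\iota_0N*\cA))=\Hom(\Lambda,N)=\Hom(M,M'). \]

The pullback of $\cE$ by a function is the free module on the constant sheaf of its graph. This gives $0^*\cE\cong\iota\Lambda$ and an associative and commutative isomorphism
$\add^*\cE\cong\cE\bt\cE$. Also $h_!\cE=(\Lambda_{\A^1})_\cA=0$. The two formulas on the right of \eqref{eq:form} now follow from base change and the projection formula.
The complex $(\pr^\vee,\mu)_!\Lambda$ on $V^\vee\times\A^1$ is constant along $\A^1$ away from the zero section of $V^\vee$, and over the zero section it is $\delta(-d)[-2d]$. So
\[ \pr^\vee_!\mu^*\cE\cong0_*\iota\Lambda(-d)[-2d]. \]
Applied to $V^\vee$, this shows that the kernel of $\Four_{V^\vee}\Four_V$ is the constant sheaf of the antidiagonal twisted by $(-d)$, as in \cite[1.2.2.1]{Lau87}. This is the inversion formula.
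Finally, biduality shows that $\DD\Four_V\DD$ is right adjoint to $\Four_{V^\vee}$. It is therefore the inverse $[-1]^*\Four_V(d)$.
\end{proof}

\begin{prop}\label{mono}
The functor $\Four_V$ takes $\iota D_{\mathrm{mon}}(V)$ onto $\iota D_{\mathrm{mon}}(V^\vee)$.
\end{prop}
\begin{proof}
We use the sheaves $L_C$ of Appendix \ref{app}. For $M\in D_{\mathrm{mon}}(V)$ put $\Rad(M)=(\pr^\vee,\mu)_!\pr^*M$, so that
\[ \Four_V(\iota M)=\Rad(M)_\cA[d]. \]
By Corollary \ref{stable}, $\Rad(M)$ is monodromic on the trivial line bundle $V^\vee\times\A^1$. By Lemma \ref{dev} it lies in the thick subcategory generated by the objects
$N\bt\delta$ and $N\bt j_!L_C$ with $N\in D(V^\vee)$. The cone of $j_!L_C\to j_*L_C$ is supported at $0$, so \eqref{eq:triv} shows that $(j_!L_C)_\cA$ lies in $\iota D(S)$.
The image of $\iota$ is thick. Hence $\Four_V(\iota M)=\iota M'$ for some $M'\in D(V^\vee)$.

Let $\theta:\Gm\times V^\vee\to V^\vee$ be the action. We have $\Rad(M)(\lambda\xi,x)=\Rad(M)(\xi,x/\lambda)$, and $L_C(x/\lambda)$ is a direct summand of
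$L_C(\lambda^{-1})\bt L_C(x)$. So $\iota\theta^*M'$ lies in the thick subcategory generated by objects $\iota(L_C(\lambda^{-1})\bt N')$ with $N'\in D(V^\vee)$.
Since $\iota$ is fully faithful, $M'$ is monodromic. Surjectivity follows from the inversion formula.
\end{proof}

\begin{lem}\label{nec}
Let $\rho$ be a tensor functor from $\cM(k)$ to the homotopy category of $D(k)$, with $\rho\iota_0\cong\id$ on $\Rep(G_k)$ as tensor functors. Then $\beta_n$ vanishes in $\Br(k)$
for every $n$ prime to $\ell$.
\end{lem}
\begin{proof}
Choose a finite quotient $\wt G$ of $\wt\pi_n$ into which $\mu_n$ injects, and put $G=\wt G/\mu_n$. Then $\wt\pi_n=\wt G\times_GG_k$.
By Theorem \ref{tann}, the algebra of functions $\Lambda^{\wt G}$ is a commutative algebra in $\cM(k)$, on which $\wt G$ acts by right translation.
Let $Y$ be the total cohomology of $\rho(\Lambda^{\wt G})$ over $\bar k$. It is a finite-dimensional graded commutative algebra with an action of $G_k\times\wt G$.
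Since $\ell\nmid n$, it contains the algebra $\Lambda^G$ as a direct summand, so it is nonzero.

The map $Y\ot Y\to\prod_{\wt G}Y$ is an isomorphism, because this holds before $\rho$ is applied. Comparing top and bottom degrees shows that $Y$ lies in degree $0$.
So $\Spec Y$ is a $\wt G$-torsor over $\Lambda$. Its set of $\overline\Lambda$-points has a commuting continuous action of $G_k$, and maps equivariantly to $G$.
Choose a point $y$ above $1\in G$ and write $\sigma y=y\,s(\sigma)$. Then $s:G_k\to\wt G$ is a continuous homomorphism lifting $G_k\to G$. It gives a section of $\wt\pi_n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Assume (iv). Corollary \ref{split} provides a section, and \S\ref{alg} with $\cC=\cP(k)$ gives (iii) and a formalism $D'$.
Every object of $E(k)$ is a successive extension of shifts of objects of $\cP(k)$. So \eqref{eq:triv} shows that $\iota:D(k)\to D'(k)$ is essentially surjective.
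If $f:\Spec k'\to\Spec k$ is finite, every $K\in E(k')$ is a direct summand of $f^*f_!K$, so the same holds over $k'$.
Propositions \ref{constr} and \ref{mono} now give (i) and the last assertions of the theorem. They also give (ii), with $\Phi=\iota^{-1}\Four_{\A^1}\iota\,[-1]$.

Conversely, by Theorem \ref{class} it suffices to produce a functor as in Lemma \ref{nec}. Given (iii), restrict $\rho$ to $\cM(k)$.
Given (ii), take $\rho=1^*\Phi$. Given (i), take $\rho(K)=\iota^{-1}h_!(\iota K\ot\cE)$. In the last case we must check that $\rho$ is a tensor functor on $(D(\A^1),*)$.
Restriction to the antidiagonal shows that $\cE$ is invertible. By full faithfulness of $\iota$, an automorphism of an invertible object of $D'(\A^m)$ is a scalar, so it is detected at the origin.
Rescale the isomorphism $\add^*\cE\cong\cE\bt\cE$ to agree at the origin with the trivialization of $0^*\cE$. It is then associative, commutative and unital, and the K\"unneth formula makes $\rho$ a tensor functor.
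In cases (i) and (ii) we have $\rho\,0_*\cong\id$, and $\rho$ kills $h^*D(k)$. So $\rho\Pi\cong\rho$, and $\rho$ restricts to a tensor functor on $\cM(k)$ with $\rho\iota_0\cong\id$.
\end{proof}

\begin{cor}
An exponential extension exists if $k$ contains $\Q^{\mathrm{ab}}$, $\mathbb R$, $\Q_p^{\mathrm{nr}}$ for some $p$, or $\Q_p(\mu_{p^\infty})$ for some $p\ne\ell$.
None of \textup{(i)--(iii)} holds if $k$ is finitely generated over $\Q$ or finite over some $\Q_p$.
\end{cor}
\begin{proof}
The fields $\Q^{\mathrm{ab}}$ and $\Q_p^{\mathrm{nr}}$ have trivial Brauer group. The assertions about the other local fields follow from the invariants of $\Delta_{p^r}$, since an extension of degree $e$ multiplies invariants by $e$.
If $k$ has degree $e$ over a purely transcendental extension of $\Q$, then $e$ kills the kernel of $\Br(\Q)\to\Br(k)$. But the class of $\Delta_{p^r}$ has order $p^r$.
\end{proof}

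\begin{rem}
The formalism $D'$ is constructed from a section of $\wt G_k\to G_k$, which plays the role of the additive character. We make no uniqueness claim, and we do not construct a perverse $t$-structure on $D'$.
\end{rem}

\section{Relation to the Fourier--Deligne and Fourier--Sato transforms}\label{s:FD}

Let $S=\Spec\Z[1/\ell]$. Recall that monodromic now means that the monodromy along orbits is pro-$\ell$.

\begin{thm}\label{uniform}
For all vector bundles $V$ over all $S$-schemes there are equivalences
\[ \Four_V:D_{\mathrm{mon}}(V)\to D_{\mathrm{mon}}(V^\vee) \]
that commute with base change and satisfy \eqref{eq:form}. They have the following properties.

\noindent(i) On complex points, $\Four_V$ is isomorphic to the Fourier--Sato transform shifted by $[d]$.

\noindent(ii) For each $p\ne\ell$ there is a nontrivial character $\psi:\F_p\to\cO^\times$ such that, over $\F_p$-schemes, $\Four_V$ is isomorphic to the
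Fourier--Deligne transform attached to $\psi$.
\end{thm}

The isomorphism in (ii) is defined over $\F_p$ itself, whereas the comparison in \cite[Corollary 4.5]{Wang} requires an algebraically closed field.
Fix a decomposition group at $p$, with Frobenius $\sigma\in\pi$. Let $\cL_\psi$ be the Artin--Schreier sheaf, and put $\sr_\psi(K)=h_!(K|_{\F_p}\ot\cL_\psi)$.

\begin{lem}\label{gauss}
For every lift $\wt\sigma\in\wt\pi$ of $\sigma$ there is a $\psi$ such that the tensor functor $\sr_\psi$ on $\cM(S)$ is isomorphic to $\omega$ with Frobenius acting by $\wt\sigma$.
\end{lem}
\begin{proof}
Let $R=\cO/\ell^r$. Objects of $\overline\cM_R$ extend over the strict henselization of $S$ at $p$, so $\sr_\psi$ defines a tensor functor on $\overline\cM_R$.
Since $L\ot\cL_\psi$ is totally wild at infinity, $\sr_\psi(j_*L[1])=R\Gamma(\Gm,L\ot\cL_\psi)[1]$. This perfect complex lies in degree $0$, and so does its reduction to the residue field.
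It is therefore a free module. It has the same rank as $L$ by the Grothendieck--Ogg--Shafarevich formula.

As in Lemma \ref{nec}, $\sr_\psi$ takes the algebra of functions $R^{\mu_n}$ to the algebra of a $\mu_n$-torsor over $R$. These torsors are trivial, and we choose points compatibly in $n$ and $r$.
If $T$ acts on $\omega(K)$ through $\mu_n$, then $K*R^{\mu_n}$ is canonically the free $R^{\mu_n}$-module on the $R$-module $\omega(K)$. Applying $\sr_\psi$ and evaluating at the chosen point
gives an isomorphism of tensor functors $\sr_\psi\cong\omega$. It carries the action of Frobenius to $\Gamma_\psi\circ\sigma$ for some $\Gamma_\psi\in A^\times$. Since Frobenius respects the tensor structure
of $\sr_\psi$, we have $(\sigma,\Gamma_\psi)\in\wt\pi$.

Conjugation by $t\in T$ multiplies a lift of $\sigma$ by $t^{1-p}$, and it does not change the isomorphism class of the tensor functor. The conjugacy classes of lifts thus form a torsor under
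$T/T^{p-1}=\mu_m$, where $m$ is the $\ell$-part of $p-1$. Replacing $\psi(x)$ by $\psi(ax)$ amounts to replacing $K(x)$ by $K(x/a)$. For $K=K_m$ this multiplies Frobenius by
$a^{-(p-1)/m}\in\mu_m$. So the elements $(\sigma,\Gamma_\psi)$ meet every conjugacy class.
\end{proof}

\begin{proof}[Proof of Theorem \ref{uniform}]
Choose a section by Corollary \ref{split}(ii), and apply \S\ref{alg} with $\cC=\cM(S)$. Propositions \ref{constr} and \ref{mono} give the functors and \eqref{eq:form}.

Let $K$ be a monodromic complex on $Y\times\A^1$. For (i), put $\sr(K)=h_!(K\ot\Lambda_H)$ on complex points, with $H$ as in Lemma \ref{halfplane}. For (ii), put
$\sr(K)=h_!(K\ot\cL_\psi)$, where Lemma \ref{gauss} attaches $\psi$ to the image of $\sigma$ under the section. In both cases $\sr$ is a tensor functor; for (i), apply the proof of Lemma \ref{halfplane} to each fiber.
It kills $h^*D(Y)$ and sends $0_*N$ to $N$. On objects coming from $\cM(S)$ it is isomorphic, as a tensor functor, to the pullback of $\rho$.
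Extend $\sr$ to ind-objects. The counit $\rho\rho_*\Lambda\to\Lambda$ then gives an augmentation of the algebra $\sr(\cA)$.

Suppose that $K_\cA\cong\iota N$. Applying $\sr$ gives an isomorphism of free $\sr(\cA)$-modules
\[ \sr(K)\ot\sr(\cA)\cong N\ot\sr(\cA). \]
Composing with the unit and the augmentation gives a map $\sr(K)\to N$. This operation on maps of free modules respects composition and identities, so the map is a natural isomorphism.
For $K=\Rad(M)[d]$ we have $N=\Four_V(M)$, while $\sr(K)$ is the classical transform by the projection formula.
\end{proof}

\appendix
\section{Generators for monodromic complexes}\label{app}

Let $S$ be $\Spec k$ or $\Spec\Z[1/\ell]$. Let $C$ be a finite \'etale quotient of the algebra $\Lambda[T]$ on which $T$ acts continuously, and whose kernel is stable under $\pi$.
It is a representation of $T\rtimes\pi$, so it defines a lisse sheaf $L_C$ on $\mathbb G_{m,S}$. The separability idempotent $e\in C\ot C$ is invariant under $\pi$ and splits the
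multiplication $C\ot C\to C$. In particular $L_C(xy)$ is a direct summand of $L_C(x)\bt L_C(y)$.

\begin{lem}\label{dev}
Let $K\in D(\Gm\times Y)$. Then $K$ lies in the thick subcategory generated by the objects $L_C\bt N$, with $N\in D(Y)$, if and only if on each geometric fiber over $Y$ its cohomology sheaves
are lisse with monodromy factoring through $T$.
\end{lem}
\begin{proof}
The condition is clearly necessary. For the converse, the thick subcategory is stable under extension by zero from locally closed subsets of $Y$. By noetherian induction and truncation, we may therefore assume that
$Y$ is normal and connected and that $K$ is a lisse sheaf. It is given by a representation $N$ of $T\rtimes\pi_1(Y)$. Using the socle filtration for $T$, we may assume that $T$ acts semisimply.

The annihilator of $N$ in $\Lambda[T]$ is stable under $\pi_1(Y)$. The image of $\pi_1(Y)$ in $\operatorname{Aut}(T)$ has finite index in the image of $\pi$. Over $k$ this holds because $Y$ is of finite type. Over $\Z[1/\ell]$ it holds because
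a Frobenius element generates an open subgroup of $\Z_\ell^\times$. So the annihilator has finitely many $\pi$-conjugates, and we let $C$ be the quotient by their intersection.
Let $T$ act on the first factor of $C\ot N$ and let $\pi_1(Y)$ act diagonally. The action map $C\ot N\to N$ is equivariant, and $v\mapsto e\,(1\ot v)$ is an equivariant section.
Thus $K$ is a direct summand of $L_C\bt1^*K$.
\end{proof}

\begin{cor}\label{stable}
Monodromic complexes are stable under tensor products, and under $f^*$ and $f_!$ for $\Gm$-equivariant maps $f$ between vector bundles.
\end{cor}
\begin{proof}
Only $f_!$ needs an argument. Let $\theta$ denote the action map. A complex $M$ is monodromic if and only if $\theta^*M$ satisfies the conditions of Lemma \ref{dev}.
We have $\theta^*f_!M=(\id\times f)_!\theta^*M$ and $(\id\times f)_!(L_C\bt N)=L_C\bt f_!N$.
\end{proof}

\end{document}
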